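\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\mult}{mult}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\begin{document}

\title{On signed graphs whose spectral radius is close to $\frac32\sqrt2$ and the undecidability of the two-distance set problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N_{\alpha,\beta}(d)$ be the largest number of unit vectors in $\R^d$ with pairwise inner products in $\{\alpha,\beta\}$, where $\beta<0\le\alpha$. Finding the limit of $N_{\alpha,\beta}(d)/d$ is the main geometric application of the Hoffman program for signed graphs. We prove that this problem is undecidable: no algorithm tells, for given algebraic $\alpha$ and $\beta$, whether $N_{\alpha,\beta}(d)/d$ tends to a given rational number. We also show that the signed analogue of the spectral radius order is an infimum which need not be attained, answering a question of Jiang, Tidor, Yao, Zhang and Zhao. The proof encodes any set of Wang tiles in one algebraic integer close to $\frac32\sqrt2$.
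\end{abstract}

\section{Introduction}

Graphs in this paper are simple. They are finite unless we say otherwise. An infinite graph has bounded degree, and its adjacency matrix acts on $\ell^2$. A \emph{signed graph} $\dot G$ has a sign on each edge, and these signs are the nonzero entries of its adjacency matrix $A(\dot G)$. \emph{Switching} is conjugation by a diagonal $\pm1$ matrix. We write $\lambda_1(\dot G)$ for the largest eigenvalue and $\mult(\lambda,\dot G)$ for the multiplicity of $\lambda$.

The \emph{Hoffman program} \cite{H72} asks for the graphs whose spectral radius lies below a given limit point. Smith \cite{S70} treated the bound $2$. Cvetkovi\'c, Doob and Gutman \cite{CDG} and Brouwer and Neumaier \cite{BN} treated $\sqrt{2+\sqrt5}$, and Woo and Neumaier \cite{WN} found the shape of the graphs up to $\frac32\sqrt2$. For signed graphs, the bound $2$ is due to McKee and Smyth \cite{MS}, and $\sqrt{2+\sqrt5}$ to Wang, Dong, Hou and Li \cite{WDHL}, whose paper is our starting point.

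As recalled in \cite{WDHL}, much of the recent interest in the program comes from geometry. Following Jiang and Polyanskii \cite{JP20}, Jiang, Tidor, Yao, Zhang and Zhao \cite{J21} expressed the maximum number of equiangular lines with a fixed angle in terms of spectral radii of graphs. In \cite[Problem 1.1]{J23} they asked for the limit of $N_{\alpha,\beta}(d)/d$ for all $-1\le\beta<0\le\alpha<1$, and they related it to a parameter $k_p(\lambda)$ of signed graphs. They solved the problem when $p\le2$ or $\lambda\in\{1,\sqrt2,\sqrt3\}$. Jiang and Polyanskii \cite{JP21} solved it for $\lambda<2.0198\ldots$. It is noted in \cite{J23} that no general method for certifying values of $k_p(\lambda)$ is known, and that it is open whether the infimum defining it is always attained.

In this paper we show that there is no such method, either for $k_p(\lambda)$ or for the geometric limit, and that the infimum need not be attained. All this happens arbitrarily close to $\frac32\sqrt2$.

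Several ideas are borrowed. The cancellation in our construction is a two-dimensional version of the one in the signed graphs $\dot T_{2k}$ of \cite{MS}, which also produces the infinite families of \cite{WDHL}. Tilings were used for a different spectral undecidability result by Cubitt, P\'erez-Garc\'ia and Wolf \cite{CPW}. Permuting three colours to make local views uniform is a device of Goldreich, Micali and Wigderson \cite{GMW}.

The results are stated in Section 2. Section 3 contains the preliminary lemmas, including a classification at $\frac32\sqrt2$. Theorem \ref{main} is proved in Section 4, and a lemma on characteristic polynomials is left to Appendix A.

\section{Main results}

For $-1\le\beta<0\le\alpha<1$, the \emph{parameters} of $(\alpha,\beta)$ are
\[
\lambda=\frac{1-\alpha}{\alpha-\beta},\qquad p=\lfloor-\alpha/\beta\rfloor+1 .
\]
Given $\lambda\ge1$ and $p$, one pair with these parameters is $(\alpha,\beta)=(p-1,-1)/(p\lambda+p-1)$. A signed graph is \emph{$p$-colourable} if its vertices can be given $p$ colours so that positive edges join equal colours and negative edges join different colours. Put
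\[
k_p(\lambda)=\inf\Big\{\frac{|V(\dot G)|}{\mult(\lambda,\dot G)}:\ \dot G\text{ is $p$-colourable},\ \lambda_1(\dot G)=\lambda\Big\}.
\]

\begin{theorem}\cite[Proposition 2.2 and Theorem 1.7]{J23}\label{known}
$(i)$ If $k=k_p(\lambda)$ is finite, then $N_{\alpha,\beta}(d)\ge\frac{k}{k-1}d-o(d)$.

$(ii)$ There is $\Delta=\Delta(\alpha,\beta)$ with the following property. In a set of unit vectors with inner products in $\{\alpha,\beta\}$, join the pairs with inner product $\beta$. After deleting at most $\Delta$ vertices, this graph differs from a complete $p$-partite graph by a graph of maximum degree at most $\Delta$.
\end{theorem}

A \emph{tile set} is a finite set of unit squares with coloured sides. A \emph{tiling} puts a translate of a tile on each cell of $\Z^2$ so that adjacent sides match. It is \emph{periodic} if it has two independent periods.

\begin{theorem}\cite{B66,GK}\label{domino}
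It is undecidable whether a tile set has a tiling, and also whether it has a periodic tiling. Some tile set has a tiling but no periodic one.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
From a tile set $\T$ and a rational $\varepsilon>0$ one can compute a monic irreducible $f\in\Z[x]$ with real roots, of degree $\kappa$ say, whose largest root $\lambda$ satisfies $|\lambda-\frac32\sqrt2|<\varepsilon$, and such that the following hold for every pair $(\alpha,\beta)$ with parameters $\lambda$ and $p\ge3$.

$(i)$ If $\T$ has a tiling, then $k_p(\lambda)=\kappa$ and $\lim N_{\alpha,\beta}(d)/d=\kappa/(\kappa-1)$.

$(ii)$ If $\T$ has no tiling, then $k_p(\lambda)>\kappa$ and $\limsup N_{\alpha,\beta}(d)/d<\kappa/(\kappa-1)$.

$(iii)$ $\T$ has a periodic tiling if and only if $f$ is the minimal polynomial of a signed graph, if and only if the ratio $\kappa$ is attained in the definition of $k_p(\lambda)$.
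\end{theorem}

Combining this with Theorem \ref{domino}, we obtain the next corollary.

\begin{corollary}
Fix $p\ge3$, and restrict $\lambda$ to any neighbourhood of $\frac32\sqrt2$.

$(i)$ No algorithm decides, for algebraic $\alpha,\beta$ with parameters $\lambda,p$ and a rational $c$, whether $N_{\alpha,\beta}(d)/d\to c$. No algorithm decides whether $k_p(\lambda)=c$.

$(ii)$ For some $\lambda$, the infimum $k_p(\lambda)$ is finite and is not attained.

$(iii)$ No algorithm decides whether there is a signed graph whose distinct eigenvalues are exactly the conjugates of a given algebraic integer $\lambda$.
\end{corollary}

\begin{remark}
$(1)$ The condition $p\ge3$ is sharp. For $p\le2$ the limit is $k/(k-1)$, where $k$ is the least order of a graph with spectral radius $\lambda$, and it is $1$ if there is no such graph \cite{J23}. So a finite search compares it with any rational $c>1$.

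$(2)$ The corollary concerns exact values. We do not claim that the limit cannot be approximated.
\end{remark}

\section{Preliminaries}

Write $\nu=\frac32\sqrt2$. This number is not an algebraic integer. We begin with two known results.

\begin{lemma}\cite[Theorem 1]{MS}\label{ms}
A connected signed graph with more than $16$ vertices and spectral radius at most $2$ has the underlying graph of an induced subgraph of some $\dot T_{2k}$. The underlying graph of $\dot T_{2k}$ is a $k$-cycle with each vertex replaced by two nonadjacent twins.
\end{lemma}

\begin{lemma}\cite[Theorem 1.5]{HNST}\label{menger}
There is a constant $w$ such that any two vertex sets in a graph of maximum degree at most $4$ are either joined by three disjoint, pairwise nonadjacent paths or separated by at most $w$ vertices.
\end{lemma}

The next lemma fixes the frequencies of the tiles.

\begin{lemma}\label{balance}
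From $\T$ one can compute a tile set $\T'$, an integer $n$ and a list $\tau_1,\dots,\tau_{6n^2}$ of tiles of $\T'$ with the following properties.

$(i)$ $\T'$ has a (periodic) tiling exactly when $\T$ has a (periodic) tiling.

$(ii)$ Every tiling by $\T'$ is one of six tilings with the same periods which together carry exactly the listed tiles on each square of a grid of $n\times n$ squares.
\end{lemma}

\begin{proof}
Tilings by $\T$ are the solutions of a periodic system of clauses in the variables ``cell $\omega$ carries $\tau$''. Apply the usual reduction of satisfiability to $3$-colouring, with one palette triangle for each $\omega$. Force neighbouring palettes to agree by joining each vertex of one to the two non-corresponding vertices of the other. Draw this graph periodically, and replace every crossing by the planar gadget of \cite{GJS}. The resulting plane graph has a (periodic) proper $3$-colouring exactly when $\T$ has a (periodic) tiling; compare Burr \cite{Bu}.

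Redraw it on a fine grid, with period $n$, so that each vertex is a tree of cells and each edge is one cell between two such trees. A colouring now assigns values $1,2,3$ to certain sides. Each cell demands either that its used sides agree or that its two used sides differ. Let $\T'$ consist of the permitted assignments at the $n^2$ positions, and let the colour of each side also record its position modulo $n$. The group $S_3$ acts on the tilings, and it is transitive on the tiles at each position. So the six images of a tiling satisfy $(ii)$.
\end{proof}

A \emph{ray} is a one-way infinite path and a \emph{line} is a two-way infinite path. A \emph{tripod} $Y$ consists of three rays attached to a central vertex. When its edges are positive, the vector $\psi_Y$ with value $2^{-j/2}$ at depth $j$ is a $\nu$-eigenvector of $Y$.

An infinite connected bipartite signed graph $\dot G$ of maximum degree at most $4$ is \emph{admissible} if

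(A1) its spectrum lies in $[-2,2]\cup\{\pm\nu\}$, and

(A2) $A(\dot G)$ has no nonzero finitely supported null vector over $\mathbb F_2$ or $\mathbb F_3$.

\begin{lemma}\label{ternary}
Let $\dot G$ be admissible, and let $F$ induce a finite graph with $k$ pendant rays. The $\nu$-eigenvectors of $\dot G$ supported in $F$ form a space of dimension $0$ if $k\le2$, and of dimension at most $1$ if $k=3$.
\end{lemma}

\begin{proof}
Make the rays positive. Write an eigenvector as $\xi+\sqrt2\,\eta$, with $\xi$ and $\eta$ on the two sides of the bipartition. Then $A\xi=3\eta$ and $A\eta=\frac32\xi$. Far along ray $i$, choose a vertex $r_i$ on the side of $\xi$. From there the eigenvector decays by the factor $2^{-1/2}$ at each step, so $\eta=\xi(r_i)/2$ at the next vertex. The pairs $(\xi,\eta)$ are thus the solutions of a rational system in finitely many unknowns. Those with entries in $\Z_{(3)}$ form a lattice $\mathcal L$ of full rank.

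Modulo $3$, both $\xi$ and $\eta$ are null vectors. By (A2), the map $(\xi,\eta)\mapsto(\xi(r_i))_i$ embeds $\mathcal L/3\mathcal L$ in $\mathbb F_3^k$. Sum $\xi\cdot A\eta-\eta\cdot A\xi$ over $F$ with its rays cut off after the $r_i$. All inner edges cancel, and we get $\frac12\sum_i\xi(r_i)^2\equiv0\pmod3$. Hence every vector in the image has weight divisible by $3$, and the lemma follows.
\end{proof}

\begin{theorem}\label{five}
An admissible signed graph is a ray, a line, a tripod, or a negative quadrangle with a ray attached at each of three or four of its vertices.
\end{theorem}

\begin{proof}
By (A1), a vector with Rayleigh quotient at least $\nu$ is a $\nu$-eigenvector.

\textbf{Case 1.} $\dot G$ contains an induced tripod $Y$. Make it positive, with central vertex $v$ and arms $(a_j),(b_j),(c_j)$. Then $\psi_Y$ is an eigenvector of $\dot G$.

Let $t\notin Y$ have a neighbour in $Y$. The signed sum of $\psi_Y$ over its neighbours is zero, and their depths have the same parity. So the greatest depth $j$ occurs exactly twice, say at $a_j$ and $b_j$. Suppose that $j\ge2$. Take the line $\cdots a_{j+1}a_jtb_jb_{j+1}\cdots$. Follow the arm $c$ inwards and then the arm $a$ outwards, up to the first vertex with a neighbour on this line. That neighbour is unique, since $\dot G$ is bipartite and no vertex of $Y$ is adjacent to both $a_j$ and $b_j$. We obtain a second induced tripod in $Y\cup\{t\}$, contrary to Lemma \ref{ternary}. Thus $t$ is joined to exactly two of $a_1,b_1,c_1$, with opposite signs. Record these signs as a vector $\rho\in\R^3$.

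Suppose that $t'$ is a second such vertex, with vector $\rho'$. The matrix $\rho\rho^T+\rho'\rho'^T$ has an eigenvector $\xi\perp(1,1,1)$ with eigenvalue $\theta\ge3$. Let $\psi$ be $2^{-(j-1)/2}\xi$ at depth $j\ge1$, zero at $v$, and $\rho\cdot\xi/\nu$ and $\rho'\cdot\xi/\nu$ at $t$ and $t'$. Then $\langle(A-\nu)\psi,\psi\rangle=(\theta-3)|\xi|^2/\nu\ge0$. So $\psi$ is a second eigenvector, again contrary to Lemma \ref{ternary}. Hence at most one outside vertex has a neighbour in $Y$. If there is none, then $\dot G=Y$.

Otherwise let $t$ be joined to $a_1,b_1$. If $\dot G-Y$ is infinite, it contains an induced ray from $t$. With the arms $a$ and $b$, this gives an induced tripod whose only outside neighbour must be $v$. So $\dot G$ is the quadrangle with four rays.

If $\dot G-Y$ is finite, then $A\le2$ on $\psi_Y^\perp$ by Lemma \ref{ternary}. A third neighbour of $t$ would give an induced line with a pendant vertex at $t$. The top eigenvector of that graph has eigenvalue $\sqrt{2+\sqrt5}$ and is orthogonal to $\psi_Y$, a contradiction. So $\dot G$ is the quadrangle with three rays.

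\textbf{Case 2.} $\dot G$ contains no induced tripod. Then it has no three disjoint, pairwise nonadjacent induced rays. Indeed, join such rays by a finite connected set. In the union, take an induced line through two of the tails, and an induced path from the third tail to a first vertex $u$ with a neighbour on the line. If $u$ has several neighbours there, delete the part of the line strictly between the two extreme ones. This gives a tripod.

By Lemma \ref{menger} and K\"onig's lemma, every ball is therefore cut off from infinity by a set $W$ of at most $w$ vertices. If a $\nu$-eigenvector vanishes on $W$ and on its neighbours, then its restriction to the finite side is an eigenvector or zero. It is zero, because $\nu$ is not an algebraic integer. So the $\nu$-eigenspace has dimension at most $5w$. It follows that at most $5w$ disjoint, pairwise nonadjacent finite induced subgraphs have spectral radius above $2$. Hence $\dot G-F$ has spectral radius at most $2$ for some finite $F$.

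By Lemma \ref{ms}, a vertex of degree at least $3$ far from $F$ has two neighbours with equal neighbourhoods. Their sum violates (A2) over $\mathbb F_2$. So $\dot G$ is a finite graph with at most two pendant rays. By Lemma \ref{ternary}, its spectral radius is at most $2$. Repeating the argument with $F=\emptyset$, we see that $\dot G$ is a ray or a line.
\end{proof}

A signed graph, finite or not, is an \emph{$r$-network} if each of its balls of radius $r$ is switching isomorphic to a ball in one of these five graphs. The polynomial $q(x)=(4-x^2)(9-2x^2)^2$ is nonnegative exactly on $[-2,2]\cup\{\pm\nu\}$.

\begin{corollary}\label{local}
From $r$ one can compute $R$ with the following property. Every connected bipartite signed graph, finite or not, with maximum degree at most $4$ and more than $4^{R+1}$ vertices which satisfies {\rm(A2)} and $q(A)\ge-1/R$ is an $r$-network.
\end{corollary}

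\begin{proof}
Consider the rooted bipartite balls of radius exactly $R$ and maximum degree at most $4$ in which both conditions hold for vectors supported within distance $R-3$ of the root. A limit of such balls as $R\to\infty$ is admissible. So for some $R$ all their central $r$-balls are as required, and a search finds this $R$.
\end{proof}

In an $r$-network with $r$ large we choose the following \emph{centres}: each vertex of degree $3$ on no quadrangle, the middle vertex of degree $3$ on each quadrangle with three such vertices, and two opposite vertices on each quadrangle with four. Deleting the centres leaves paths and cycles, called \emph{strands}. We write
\[
A=\begin{pmatrix}0&B\\B^T&A'\end{pmatrix},\qquad BB^T=3I,
\]
with the centres first. A path strand of \emph{length} $\ell$ has vertices $1,\dots,\ell-1$ and \emph{ends} at $0$ and $\ell$. Infinite strands are allowed.

With the strands switched to be locally positive, a row of $B$ is a signed sum of vectors belonging to \emph{sites}. A site is either an end, with vector $e_1$ or $e_{\ell-1}$, or a \emph{dipole} at a position $j$, with vector $e_{j+1}-e_{j-1}$. A centre has either three ends, or one dipole and one end which it shares with no other centre. Distinct sites on a strand are at distance at least $r-O(1)$.

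The next lemma says that the spectrum just below $2$ is governed by an integer matrix. Its estimates are uniform in the graph and effective. Put $x(y)=2\cos\frac{\pi}{L+y}$.

\begin{lemma}\label{edge}
Fix $\mu\ge0$. Let $L\to\infty$, $r\to\infty$ and $L'=L-o(L)$, and let $\Lambda$ be $L^{1/4}$ or $L^{1/4}/4$. Suppose that every spectral point above $x(\mu)$ of an $r$-network is within $2^{-L'/2}$ of $\nu$. Let $D$ be the diagonal matrix of the numbers $\ell-L$ for the strands with $|\ell-L|\le\Lambda$, where cycles are counted twice. Then there is an integer matrix $S$, with $\|S^TS\|\le h$ for an absolute constant $h$, such that $M=D-S^TS$ satisfies the following for $|y|\le\Lambda/2$.

$(i)$ If $y\in\spec M$, then $x(y+o(1))\in\spec A$.

$(ii)$ If $x(y)\in\spec A$, then $y+o(1)\in\spec M$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Routes.} For $x>\|A'\|$ put $\M(x)=x-B(x-A')^{-1}B^T$. This operator is invertible exactly when $x\notin\spec A$. Its derivative is at least $I$, and is bounded near $\nu$.

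Let $z=2^{-1/2}$. On a line, $(\nu-A')^{-1}$ has entries $\sqrt2z^{|i-j|}$. On other strands it is given by the method of images, in which an end and its image form a dipole. A \emph{route} from a centre $u$ to a centre $v$ starts at a site of $u$, runs along the strand, turns back only at ends, and stops at a site of $v$ after $k>0$ steps. The terms with $k=0$ give $zBB^T=\nu I$, and the other terms give
\begin{equation}\label{routes}
-\sqrt2\,\M(\nu)_{uv}=\sum_{\text{routes}}\pm z^{k}.
\end{equation}
A route and its reverse have the same sign. A route which returns to its starting site after exactly one reflection has sign $-$. There are $O(1)$ routes of each length from $u$, so $\M(\nu)=o(1)$.

Consequently the top and the bottom of $\spec\M(x)$ each vanish at some $x$ near $\nu$. These points lie in $\spec A$, whence $\|\M(\nu)\|=O(z^{L'})$. We conclude that the shortest route from $u$ to $v$ either has length at least $L'-O(1)$, or is within $O(1)$ in length of a route of opposite sign.

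\textbf{Step 2. Dipoles.} Let $v$ have a dipole on a strand of length $\ell$, and let its end belong to a strand of length $\ell'$. We apply Step 1 to the routes from $v$ to $v$.
\begin{itemize}
\item If the two strands are distinct paths, then the competing routes are single reflections, and all have sign $-$. So $\ell'$ and the distances from the dipole to the ends of its strand are at least $L'/2-O(1)$.
\item If the strands coincide, put the end of $v$ at $0$ and its dipole at $j$. The competing terms are $\pm2z^j-z^{2(\ell-j)}$. So either both distances are at least $L'/2-O(1)$, or $j=2\ell/3+O(1)$. At most two dipoles on a strand are of this kind.
\item If the first strand is a cycle, the competing terms are $\pm2z^\ell-z^{2\ell'}$. So $\ell'\ge\frac12\min(\ell,L')-O(1)$.
\end{itemize}
Now take two dipoles on one strand, neither of the second kind. The direct route between them can be cancelled only by a route going the other way round a cycle, or by a strand joining the ends of the two centres. So their distance is at least $\frac12\min(\ell,L')-O(1)$. In particular, any stretch of at most $2L$ vertices on a strand has an absolutely bounded number of sites.

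\textbf{Step 3. Lengths.} A positive cycle strand would give the eigenvalue $2$, so all cycle strands are negative. Suppose that a strand has length at least $L+K$, where $K>\mu$ is a fixed integer. Put $\phi(j)=\sin\frac{\pi j}{L+K}$ on $L+K-1$ consecutive vertices, and $\phi=0$ elsewhere. Then $\phi$ has Rayleigh quotient $x(K)$, and $\|(A-x(K))\phi\|^2=O(L^{-2})$ by Step 2. Since $A$ has no spectrum strictly between $x(\mu)$ and $\nu-z^{L'}$, we have
\[
(x(K)-x(\mu))(\nu-z^{L'}-x(K))\|\phi\|^2\le\|(A-x(K))\phi\|^2 .
\]
This gives $K=\mu+O(1)$. So every strand has length at most $L+\mu+O(1)$.

\textbf{Step 4. Elimination.} The eigenvalues of a strand are $x_k=2\cos(\pi k/\ell)$. On a negative cycle $k$ is odd, and $x_1$ is double. Let $\mathcal N$ be spanned by the $x_1$-eigenvectors of the strands with $|\ell-L|\le\Lambda$. Put $x=x(y)$, and let $G$ be the inverse of $x-A'$ on $\mathcal N^\perp$.

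The matrix $(2-A')^{-1}$ has entries $i(\ell-j)/\ell$ for $i\le j$ on a path, and $\ell/4-|i-j|/2$ on a negative cycle. So $a^T(2-A')^{-1}b=a^Tb+O(1/\ell)$ for site vectors $a,b$ on one strand. A unit $x_k$-eigenvector has inner product $O(k\ell^{-3/2})$ with a site vector, and hence contributes $O(1/\ell)$ to this expression. Replacing $2$ by $x$ changes that contribution by $O(1/\ell)\cdot(2-x)/|x-x_k|$. These changes add up to $O(1/\ell)$ over $k\ge2$. For $k=1$ and $\ell<L-\Lambda$, the change is $O(1/\Lambda)$. Therefore
\[
x-BGB^T=x-BB^T+o(1)=-I+o(1).
\]

Let $B_0$ be the restriction of $B$ to $\mathcal N$, in the basis of normalized sine waves. In units of $(2\pi^2/L^3)^{1/2}$, an end contributes $\pm1+o(1)$ to $B_0$, and a dipole at $j$ contributes $\pm2\cos(\pi j/\ell)+o(1)$. On a path, Step 2 gives $j/\ell=\frac12+o(1)$ or $\frac23+o(1)$. On a cycle there are at most two dipoles, and they are nearly antipodal. There we use the sine and cosine waves based at one of them. In every case the contribution is an integer up to $o(1)$. Thus $B_0=(2\pi^2/L^3)^{1/2}(S+o(1))$, where $S$ is an integer matrix with bounded absolute row and column sums.

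The Schur complement of $x-A$ on $\mathcal N$ is now
\[
x-A'|_{\mathcal N}-B_0^T(x-BGB^T)^{-1}B_0=\frac{2\pi^2}{L^3}\big(y-M+o(1)\big).
\]
It is not invertible when $x\in\spec A$, which proves $(ii)$. Otherwise its inverse is a compression of $(x-A)^{-1}$, which proves $(i)$.
\end{proof}

\section{Signed graphs which encode a tile set}

In this section we prove Theorem \ref{main}. We replace $\T$ by the tile set of Lemma \ref{balance}, with its list $\tau_1,\dots,\tau_{6n^2}$. The proof is divided into four subsections.

\subsection{The construction}

Let $\Omega$ be the set of cells of several copies of $\Z^2$ or of a torus, with the sides coloured in any way. We first define finitely many index sets, called \emph{nodes}, and some matrices between them. A \emph{fork} $\Phi:Q\to P$ is a $P\times Q$ matrix with entries $0,\pm1$ which has one nonzero entry in each row and two in each column.

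The main nodes are $C=\Omega$, two copies $X,Y$ of $\Omega\times[2]$, and $K=\Omega\times[2]\times[2]$. Put $h_\pm=(1,\pm1)$, $\delta_+=0$ and $\delta_-=1$. For $a,b\in\{+,-\}$ define the forks
\begin{align*}
u_a&:C\to X,& e_\omega&\mapsto e_{\omega+(\delta_a,0)}\otimes h_a,&
U_a&:Y\to K,& e_\omega\otimes\eta&\mapsto e_{\omega+(\delta_a,0)}\otimes h_a\otimes\eta,\\
v_b&:C\to Y,& e_\omega&\mapsto e_{\omega+(0,\delta_b)}\otimes h_b,&
V_b&:X\to K,& e_\omega\otimes\xi&\mapsto e_{\omega+(0,\delta_b)}\otimes\xi\otimes h_b.
\end{align*}
Then $U_av_b=V_bu_a$. We label $\omega\in C$ by its four side colours. We label $(\omega,i)\in X$ by the west colour of $\omega$, and $(\omega,i)\in Y$ by the south colour.

Let $\Phi_\pm:Q\to P$ be one of the four \emph{pairs} $u_\pm,v_\pm,U_\pm,V_\pm$. Write $P=\Pi\times[2]$ so that the columns of $\Phi_\pm$ are the vectors $e_\pi\otimes h_\pm$, $\pi\in\Pi$. For each pair we add four nodes
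\[
P'=\Pi\times[4],\quad P''=\Pi\times[8],\quad P^o=\Pi\times\{1,3,5,7\},\quad P^e=\Pi\times\{2,4,6,8\},
\]
and four forks which act on the last coordinate. The forks $\Psi_1:P\to P'$ and $\Psi_2:P'\to P''$ send $e_k$ to $e_{2k-1}+e_{2k}$. The forks $P^o\to P''$ and $P^e\to P''$ send $e_k$ to $e_k-e_{k+1}$, with indices modulo $8$. An element $(\pi,k)$ of $P^o$ or $P^e$ has label $k$, and $R_k$ denotes the matrix of the columns with label $k$.

\medskip\noindent\textbf{The skeleton.} For each node $P$ choose a tree $T_P$ whose inner vertices have degree $3$. Its leaves are called \emph{ports}. There is one port for each fork starting or ending at $P$, and a \emph{label port} if $P$ is labelled. The tree $T_C$ also has a \emph{ring port}. For each pair, the two ports at its target must have a common neighbour.

Take a copy of $T_P$ for every element of $P$. For a fork $\Phi:Q\to P$ and $c\in Q$, identify the $\Phi$-port of $c$ with the $\Phi$-ports of the two elements in the support of $\Phi e_c$. We call the result a \emph{fork vertex}. A \emph{group} is a sequence of cells carrying $\tau_1,\dots,\tau_{6n^2}$. Choose disjoint groups, and join the ring ports of each group in cyclic order by a cycle, its \emph{ring}. When $\T$ has a tiling, Lemma \ref{balance} allows us to partition $\Omega$ into groups.

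Subdivide each edge by three or four vertices, called \emph{relays}. The resulting edges are \emph{wires}. Each vertex of degree $3$ \emph{owns} one incident wire, chosen in the same way in all copies. A fork vertex owns the wire on the source side, a ring port owns the wire in $T_C$, and the common neighbour of the target ports of a pair owns its third wire. We choose the number of relays so that each edge has an even number of unowned wires.

Two wires, or two relays, have the same \emph{type} if they occupy the same place in copies of one tree $T_P$, or the same place on their rings. The types of the last wire and the last relay before a label port also record the label. Wires in the trees are \emph{visible}.

Finally, attach a \emph{lollipop} to each relay. It consists of a wire to a new vertex and a wire, the \emph{loop}, from that vertex to itself. The types of these two wires record the type of the relay.

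\medskip\noindent\textbf{The lengths.} A visible wire of type $i$ has length $L+m_i$. The $m_i$ are distinct; $m_i$ is twice a prime if the wire is owned, and an odd prime otherwise. The integer $L$ is even and divisible by all differences $m_i-m_j$ with $i\ne j$. The remaining types of wire receive distinct prime lengths, namely the largest primes below $L-\sqrt L$. By the prime number theorem these are $L-o(L)$, effectively.

Replace each wire by a path of its length, and delete the ports which are still leaves. At a fork vertex, the two edges on the target side receive the signs of the column of the fork. All other edges are positive.

Number the types of relay $1,\dots,g$, and let $t=(t_0,\dots,t_g)$ consist of complex numbers of modulus $1$. Give one edge of each ring the weight $t_0$, and one edge of each loop at a relay of type $j$ the weight $t_j$, always in the same place. Use the conjugate weight in the opposite direction. This defines a Hermitian matrix $A(t)$.

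\medskip\noindent\textbf{The blocks.} To a cell $\omega$ we assign a subspace at each node. At $C,X,Y,K$ it is spanned by $e_\omega$, by the $u_ae_\omega$, by the $v_be_\omega$ and by the $U_av_be_\omega$, respectively. For a pair $\Phi_\pm:Q\to P$, write the image of the subspace at $Q$ under $\Phi_\pm$ as $\Pi_\omega^\pm\otimes h_\pm$. At $P'$ and $P''$ take
\[
(\Pi^+_\omega\otimes\mathbf 1)\oplus(\Pi^-_\omega\otimes\mathbf 1^\perp),
\]
and at $P^o$ and $P^e$ take $\Pi_\omega^-\otimes\R^4$. At every node these subspaces form an orthogonal decomposition. It is respected by the forks, hence by their transposes, and by the projections on label classes.

Away from the rings, the graph consists of layers indexed by nodes or label classes, joined by identities, inclusions and forks. Therefore each group has a finite-dimensional invariant subspace, spanned by finitely supported integer vectors. The restriction $\hat A(t)$ of $A(t)$ to this subspace depends only on the list, the lengths and $t$. In particular, it is defined whether or not $\T$ has a tiling.

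Let $S^0$ be the signed incidence matrix between the vertices of degree $3$ and the visible wires. Let $E_i^0$ be the projection on the wires of type $i$, and put $H^0=-(S^0)^TS^0$. We write $M^0(s)$ for the restriction of $\sum_is_iE^0_i+H^0$ to the subspace of one group. Note that $\|H^0\|\le6$.

\begin{lemma}\label{model}
Fix $m=(m_i)$, put $\mu=\max m_i$, and let $L\to\infty$. Uniformly in $t$, each of $\pm\hat A(t)$ has eigenvalues above $x(\mu)$, and all of them are within $2^{-L/2+o(L)}$ of $\nu$. Moreover, $(i)$ and $(ii)$ of Lemma \ref{edge} hold for $\pm\hat A(t)$ and $M^0(m)$, with $\Lambda=L^{1/4}$.
\end{lemma}

\begin{proof}
Each edge of the skeleton has even total length, so $-\hat A(t)$ is similar to some $\hat A(t')$. The strands are the wires, and there are no dipoles. By (\ref{routes}), $\|\M(\nu)\|\le2^{-L/2+o(L)}$. Since $\|A'\|\le x(\mu)$ and $\M'\ge I$, the first assertion follows. The second is Step 4 of Lemma \ref{edge}, with $S=S^0$. The weights $t_j$ lie on wires of length at most $L-\sqrt L$ and affect only the error terms. All operators in these calculations respect the subspace of a group, so the conclusions hold on that subspace.
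\end{proof}

The next lemma turns the whole construction into a single algebraic integer. It is proved in Appendix A.

\begin{lemma}\label{irr}
For fixed $m$ and large $L$, there are roots of unity $t_0,\dots,t_g$ of $2$-power order such that $\det(x-\hat A(t))$ divides a monic irreducible $f\in\Z[x]$ with $f(0)$ prime to $6$.
\end{lemma}

Fix such $t$ and $f$; they can be found by a search. Write $t_j=\zeta^{a_j}$, where $\zeta$ has order $2^{k+1}$. In $A(t)$, replace $\zeta$ by the $2^k\times2^k$ signed cyclic permutation matrix with characteristic polynomial $x^{2^k}+1$, and replace $1$ by the identity. This gives a signed graph $\dot G_\Omega$ of maximum degree $3$, whose adjacency matrix is similar to the direct sum of the Galois conjugates of $A(t)$. Thus the characteristic polynomial on the subspace of a group is a power of $f$. Every root of $f$ is an eigenvalue of some $\hat A(t')$, so Lemma \ref{model} applies to it.

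\subsection{From a signed graph to a family of integer matrices}

\begin{lemma}\label{family}
One can compute $m$ and $L_0$ such that the following holds for $L\ge L_0$. Suppose that a nonempty connected signed graph, finite or not, satisfies $f(A)=0$. Then there are a bounded symmetric integer matrix $H$ and a partition of its indices into the types occurring in $M^0$, with projections $E_i$, such that $M(s)=\sum_is_iE_i+H$ satisfies
\begin{equation}\label{contain}
\spec M(s)\subseteq\spec M^0(s)\quad\text{for all real }s.
\end{equation}
Each of these types occurs, and $H$ is finite if the graph is finite.
\end{lemma}

\begin{proof}
Since $f$ is irreducible, every root of $f$ is in the spectrum. Pass to a component of the bipartite double. Its spectrum consists of the roots of $f(x)f(-x)$. Its spectral radius is below $\sqrt5$, so its degrees are at most $4$. It satisfies (A2), because $f(0)$ is prime to $6$. By Lemma \ref{model} it has eigenvalues tending to $2$ from below, so its order tends to infinity with $L$. By Corollary \ref{local} it is an $r$-network with $r\to\infty$, and Lemma \ref{edge} applies.

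First take $\Lambda=L^{1/4}$. A diagonal entry of $D$ is within $h$ of $\spec M$. By Lemmas \ref{edge} and \ref{model}, every strand with $|\ell-L|\le\Lambda/4$ therefore has $|\ell-L-m_i|\le h+7$ for some type $i$ occurring in $M^0$. We choose the $m_i$ more than $2h+20$ apart, so this $i$ is unique.

Now apply Lemma \ref{edge} with $\Lambda/4$. It gives $M=\sum m_iE_i+H$ with $\|H\|\le2h+7$. The spectra of $M$ and $M^0(m)$ are within $o(1)$ of each other. In particular, every type occurs.

Let $\chi(s;y)=\det(y-M^0(s))$, which has integer coefficients. The integer matrix $\chi(m;M)$ has norm $o(1)$, so it vanishes for large $L$. Each entry of $\chi(s;M(s))$ is an integer polynomial in $s$, with degree and coefficients bounded computably in terms of $\T$ alone. We choose $m$ so that it is a zero of none of the finitely many nonzero polynomials obeying these bounds. This is possible because each $m_i$ ranges over an infinite set. Then $\chi(s;M(s))=0$ identically, which gives (\ref{contain}). All the estimates used are effective, so $L_0$ is computable.
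\end{proof}

\subsection{From the family to a tiling}

\begin{lemma}\label{tiling}
If there is a family $M(s)$ as in Lemma \ref{family}, then $\T$ has a tiling. If $H$ is finite, then $\T$ has a periodic tiling.
\end{lemma}

\begin{proof}
Letting the other variables tend to infinity, we see that (\ref{contain}) also holds for the principal submatrices on any set $\mathcal I$ of types. Fix $i\in\mathcal I$. When the $s_j$ with $j\in\mathcal I\setminus\{i\}$ are large, the Schur complement on type $i$ is $s_i+\Sigma$, where
\[
\Sigma=H_{ii}+\sum_{k\ge1}\ \sum_{j_1,\dots,j_k\in\mathcal I\setminus\{i\}}(-1)^k\frac{H_{ij_1}H_{j_1j_2}\cdots H_{j_ki}}{s_{j_1}\cdots s_{j_k}} .
\]
Define $\Sigma^0$ from $M^0$ in the same way. Then $\spec\Sigma\subseteq\spec\Sigma^0$.

Suppose that wires of types $i$ and $j$ never meet, and take $\mathcal I=\{i,j\}$. Then $\Sigma$ is annihilated by a fixed polynomial with simple roots. The coefficient of $1/s_j$ in this identity shows that $H_{ij}H_{ji}$ has zero compression to every eigenspace of $H_{ii}$. So $H_{ij}=0$.

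We shall repeatedly use the following principle. \emph{If $\Sigma^0$ is scalar, possibly after identifying some variables, then $\Sigma$ is the same scalar, so their coefficients agree.} Divide the wires with types in $\mathcal I$ into connected clusters. Then $\Sigma^0$ is scalar whenever the wires of type $i$ lie in distinct clusters and these rooted clusters are switching isomorphic. This is the situation in each use below, except (R2) and (R6).

If $\mathcal I$ is a path of types starting at $i$, consider the monomial in which the last type has exponent $-1$ and the inner types have exponent $-2$. Its coefficient is $\pm W^TW$, where $W$ is the product of the blocks along the path. If $\mathcal I$ is a cycle, the monomial with all exponents $-1$ has coefficient $\pm(W+W^T)$, where $W$ is the product round the cycle.

Call a type in $T_P$ \emph{plain} unless its wires end at a label port or at the port of a fork with target $P$. For adjacent plain types, $H_{ij}H_{ji}=I$ and $H_{ji}H_{ij}=I$. So $H_{ij}$ is a signed permutation matrix. Round the three types at an inner vertex, the product is orthogonal with symmetric part $-I$, so it equals $-I$. As $T_P$ is a tree, we may reindex and switch so that all its plain types have one index set $\tilde P$, and all blocks between adjacent ones are $-I$.

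Apply the principle at the last plain type before a label port, with the label variables identified, and then at each label type. This matches $\tilde P$ bijectively with the indices of the label types. So the elements of $\tilde P$ acquire labels. For each fork $Q\to P$, the product of the two blocks leading from the source wire to the first plain wire of $T_P$ is an integer $\tilde P\times\tilde Q$ matrix. From now on, the names of the forks refer to these new matrices.

\medskip\noindent\textbf{Claim 1.} The following relations hold.
\begin{itemize}
\item[(R1)] $\Phi^T\Phi=2I$ for each of these matrices $\Phi$.
\item[(R2)] $\Phi_+\Phi_+^T+\Phi_-\Phi_-^T=2I$ for each pair.
\item[(R3)] For $k,k'\le7$ of opposite parity, $R_{k'}^TR_k$ is a signed permutation matrix if $|k-k'|=1$, and is zero otherwise.
\item[(R4)] The matrices $Z_k=R_k^T\Psi_2\Psi_1\Phi_-$ satisfy $Z_4^TZ_4=4I$, and $Z_k=0$ for $k\ne4,8$.
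\item[(R5)] $U_av_b=V_bu_a$.
\item[(R6)] If $c\in\tilde C$ has label $\tau$, then the elements in the supports of $u_+e_c$, $u_-e_c$, $v_+e_c$, $v_-e_c$ have as labels the west, east, south and north colours of $\tau$, respectively.
\end{itemize}

For (R1), use the path of three types starting at the source wire. For (R3), use the path from label $k$ through $T_{P''}$ to label $k'$, and its reverse. For (R4), use the path from the source wire of $\Phi_-$ through $T_P,T_{P'},T_{P''}$ to label $k$. In these last two cases a cluster lies over a single element of $\Pi$.

For (R5), use the cycle through $T_C,T_Y,T_K,T_X$, with $i$ in $T_C$. A cluster lies over one element of $C$, two elements of each of $X$ and $Y$, and four elements of $K$. We find that $(V_bu_a)^TU_av_b$ has symmetric part $4I$. By (R1), the difference $U_av_b-V_bu_a$ then has zero Gram matrix.

For (R2), let $i$ be the third type at the common neighbour of the two target ports. Take the two paths from $i$ to the source wires of $\Phi_\pm$, and identify their corresponding variables. A cluster contains two wires of type $i$. One symmetry of the cluster interchanges them. Another changes the sign of the second and interchanges the two paths. So $\Sigma^0$ is scalar, and the walks to the source wires and back give (R2).

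For (R6), start at the label type $\tau$. The summands of $M^0$ belonging to cells with tile $\tau$ are equal, and each is one-dimensional at this type. So $\Sigma^0$ is scalar. The product along the path to any wrong side colour is zero in $M^0$, and hence in $M$. This proves Claim 1.

\medskip
Fix a pair. By (R1) and (R2), the columns of $\Phi_+$ and $\Phi_-$ together form an orthogonal basis of integer vectors of squared norm $2$. So $\tilde P$ splits into \emph{couples}, each of which is the support of exactly two columns.

\medskip\noindent\textbf{Claim 2.} No couple supports two columns of $\Phi_-$.

Otherwise some coordinate vector equals $\Phi_-\xi$ with $|\xi|^2=\frac12$. Then $\eta=\Psi_2\Psi_1\Phi_-\xi$ is an integer vector with $|\eta|^2=4$. By (R4), $|R_4^T\eta|^2=2$ and $R_k^T\eta=0$ for $k\ne4,8$. So two columns of $R_4$ have inner product $\pm1$ with $\eta$.

By (R1) and (R3), each of them lies in a chain of columns $\rho_1,\dots,\rho_7$ of $R_1,\dots,R_7$. Consecutive vectors of a chain have inner product $\pm1$, and all other pairs among the fourteen vectors are orthogonal. Two vectors with equal supports would be congruent modulo $2$, and so would have the same neighbours in the chains. This does not occur in a disjoint union of paths on seven vertices. Hence orthogonal vectors here have disjoint supports.

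The two chains therefore occupy disjoint sets of eight coordinates, with $\rho_k=\pm(e_k-e_{k+1})$ after sign changes. On each set, $\eta=(a,a,a,a,b,b,b,b)$ with $|a-b|=1$. So $|\eta|^2\ge8$, a contradiction. This proves Claim 2.

\medskip
By Claim 2 there are injections $\sigma_1,\sigma_2:\tilde C\to\tilde C$ with $u_-\equiv u_+\sigma_1$ and $v_-\equiv v_+\sigma_2$ modulo $2$. By (R5), modulo $2$,
\begin{align*}
U_-v_-&\equiv U_-v_+\sigma_2=V_+u_-\sigma_2\equiv U_+v_+\sigma_1\sigma_2,\\
U_-v_-&\equiv V_-u_+\sigma_1=U_+v_-\sigma_1\equiv U_+v_+\sigma_2\sigma_1 .
\end{align*}
The support of $U_-v_-e_c$ consists of two couples, and each supports only one column of $U_+$. Hence $v_+\sigma_1\sigma_2e_c$ and $v_+\sigma_2\sigma_1e_c$ have the same support. This is the support of $v_-\sigma_1e_c$, which carries only one column of $v_+$. So $\sigma_1\sigma_2=\sigma_2\sigma_1$.

Choose $c\in\tilde C$, and put the label of $\sigma_1^i\sigma_2^jc$ on the cell $(i,j)$. By (R6) this tiles a quadrant, so $\T$ tiles the plane by compactness. If $\tilde C$ is finite, then $\sigma_1$ and $\sigma_2$ are permutations of finite order, and we obtain a periodic tiling.
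\end{proof}

\subsection{Multiplicities and two-distance sets}

\noindent\emph{Proof of Theorem \ref{main}.} Take $m$ and a large $L\ge L_0$ from Lemma \ref{family}, and take $f$ from Lemma \ref{irr}. Lemma \ref{model} gives $|\lambda-\nu|<\varepsilon$.

Conjugate eigenvalues of an integer matrix have equal multiplicities, so $k_p(\lambda)\ge\kappa$. Consider $N$ unit vectors in $\R^d$ with inner products in $\{\alpha,\beta\}$, and let $G$ be the graph of Theorem \ref{known}$(ii)$. Their Gram matrix is a multiple of $\lambda I-A(G)+\frac{\alpha}{\alpha-\beta}J$, where $J$ is the all-one matrix. Delete the exceptional vertices and subtract the adjacency matrix of the complete $p$-partite graph, which has rank at most $p$. We obtain a signed graph $\dot G$ with $N-O(1)$ vertices, maximum degree at most $\Delta$, and
\begin{equation}\label{mult}
N-d-O(1)\le\mult(\lambda,\dot G)\le N/\kappa .
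\end{equation}
In particular, $N_{\alpha,\beta}(d)\le\frac{\kappa}{\kappa-1}d+O(1)$.

$(i)$ Let $\Omega$ consist of the six tilings of Lemma \ref{balance}, with one group over each $n\times n$ square. Then $A(\dot G_\Omega)$ is a direct sum of finite blocks, each with the same characteristic polynomial $f^e$. Switch so that every wire has zero or three negative edges. Give all vertices of degree $3$ the same colour, and advance the colour by one modulo $3$ at each negative edge along a wire. This is a valid $3$-colouring.

The subspace of a group is supported within bounded distance of its square. The supports for an $R\times R$ array of squares therefore induce a subgraph with at most $(R+O(1))^2e\kappa$ vertices. Its largest eigenvalue is $\lambda$, with multiplicity at least $R^2e$. So $k_p(\lambda)=\kappa$, and Theorem \ref{known}$(i)$ gives the limit.

$(ii)$ Suppose that $\limsup N_{\alpha,\beta}(d)/d=\kappa/(\kappa-1)$. By (\ref{mult}) there are signed graphs of bounded degree, on $N\to\infty$ vertices, for which $f(A)$ has rank $o(N)$. This integer matrix has bounded norm. So $\operatorname{tr}f(A)^2=o(N)$, and only $o(N)$ of its rows are nonzero. Hence there are balls of arbitrarily large radius which avoid those rows. A limit of such balls is a connected signed graph, finite or not, with $f(A)=0$. By Lemmas \ref{family} and \ref{tiling}, $\T$ has a tiling. Thus, if $\T$ has no tiling, the upper limit is smaller than $\kappa/(\kappa-1)$. Theorem \ref{known}$(i)$ then shows that $k_p(\lambda)>\kappa$.

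$(iii)$ A periodic tiling allows us to take six tori for $\Omega$. Then $\dot G_\Omega$ is finite and, after switching, attains the ratio $\kappa$. Any signed graph attaining this ratio has minimal polynomial $f$. Finally, a signed graph with minimal polynomial $f$ gives a periodic tiling by Lemmas \ref{family} and \ref{tiling}. \qed

\section*{Appendix A}
\setcounter{section}{1}\setcounter{theorem}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{\Alph{section}}

Dvornicich and Zannier proved the following form of Hilbert's irreducibility theorem over the maximal cyclotomic field $\mathbb Q^{\rm ab}$.

\begin{lemma}\cite[Corollary 1]{DZ}\label{dz}
Let $G\in\mathbb Q^{\rm ab}[t,x]$, and suppose that $G(t^e,x)$ is irreducible for every $e\ge1$. Then $G(\zeta,x)$ is irreducible over $\mathbb Q^{\rm ab}$ for all but finitely many roots of unity $\zeta$.
\end{lemma}

Put $c_j=t_j+t_j^{-1}$. Let $a_\ell(x)$ be the characteristic polynomial of the path on $\ell-1$ vertices. If $\ell$ and $\ell'$ are coprime, then so are $a_\ell$ and $a_{\ell'}$. A loop of length $\ell$ and weight $t_j$ has characteristic polynomial $b_\ell(x)-c_j$, where $b_\ell(2\cos\theta)=2\cos\ell\theta$.

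Let $p_j$ be the characteristic polynomial of a lollipop of type $j$ without its relay. Let $q_j$ be the one obtained when the neighbour of the relay is also deleted. The path recurrence gives $(p_j,q_j)$ from $(b_\ell-c_j,a_\ell)$ by a matrix in $SL_2(\Z[x])$. Thus $s_j=q_j/p_j$ is a nonconstant M\"obius function of $c_j$, unless $a_\ell(x)=0$. In that case $s_j$ is a constant, possibly $\infty$, and we say that type $j$ is \emph{frozen} at $x$.

Let $\hat A_0$ be $\hat A(t)$ with the lollipops removed. In this appendix, $E_j$ is the projection on the relays of type $j$, and $d_j$ is its rank on the subspace of a group. Types with $d_j=0$ are ignored. Eliminating the lollipops gives
\begin{equation}\label{det}
F:=\det(x-\hat A(t))=\Theta\prod_jp_j^{d_j},\qquad \Theta=\det\Big(x-\hat A_0-\sum_js_jE_j\Big).
\end{equation}
The subspace of a group has an integral basis, so $F\in\Z[x,c_0,\dots,c_g]$. Each part of $\hat A(t)$ off the ring is attached to it at a single vertex. Hence $F=F_0-c_0F_1$, where $F_0$ is free of $c_0$, and $F_1$ is the characteristic polynomial left after deleting the ring.

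We use the following fact twice. If $H$ is Hermitian, $E$ is an orthogonal projection and $\det(H+sE)$ vanishes identically, then $H\psi=E\psi=0$ for some $\psi\ne0$. Indeed, take a null vector for $s=\sqrt{-1}$ and consider the imaginary part of the quadratic form.

\begin{lemma}\label{coprime}
The polynomials $F_0$ and $F_1$ are coprime.
\end{lemma}

\begin{proof}
\textbf{Case 1.} A common factor depends on $x$ only. Let $x$ be one of its roots, which is real. Since the loops have distinct prime lengths, at most one type is frozen at $x$. By (\ref{det}) and the fact above, there is a nonzero $\psi$ which vanishes at all unfrozen relays and satisfies $(x-\hat A_0)\psi=0$ away from the frozen relays.

Every edge of the skeleton has three consecutive relays, and the two wires between them have coprime lengths. So $\psi$ vanishes on each edge without a frozen relay, including its endpoints. Every branch vertex of the skeleton lies on such an edge.

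If there is a frozen type, the length of its loop divides the length of no wire of the skeleton. So $\psi$ vanishes on any wire at both of whose ends it vanishes. On an edge with a frozen relay, this leaves only the two wires at that relay. The equation at a neighbouring relay shows that $\psi$ vanishes on one of them, and at the frozen relay. It then vanishes on the other. Thus $\psi=0$, a contradiction.

\textbf{Case 2.} A common factor involves some $c_j$. Fix a large real $x$ at which it remains nonconstant. The monomial $\prod s_j^{d_j}$ has a nonzero constant coefficient in $\Theta$. So the M\"obius changes of variables turn the factor into a nonconstant factor $\Xi$ of $\Theta$ which is free of $c_0$. Like $\Theta$, it has a monomial in the $s_j$ divisible by all its other monomials.

Eliminate all vertices other than relays. Then $\Theta$ is a constant multiple of $\det(\mathcal K-\sum s_jE_j)$, with $\mathcal K$ Hermitian. Between neighbouring types, the block of $\mathcal K$ is a nonzero multiple of an identity, an inclusion, a fork, or the transpose of one of these. For a set $\mathcal I$ of types, take leading coefficients in all the other $s_j$. This turns $\Xi$ into a factor $\Xi_{\mathcal I}$ of the principal minor on $\mathcal I$, with unchanged degrees in the remaining variables.

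Call a type \emph{active} if its variable occurs in $\Xi$. Let $\mathcal I$ consist of the types along a tree of paths from an active type $i$, and suppose that the products $W_e$ along the paths to the final types $e$ have no common null vector. We claim that some final type is active.

Suppose not. Give all the variables of $\mathcal I\setminus\{i\}$ a large value $s$, and let $s_i$ be a root of $\Xi_{\mathcal I}$. This root is real. The fact above gives a null vector $\psi$ on $\mathcal I$ which vanishes on all final types. But $\psi_i\ne0$, and
\[
\psi_e=s^{-k_e}\big(W_e\psi_i+O(|\psi_i|/s)\big),
\]
where $k_e$ is the length of the path to $e$. This contradiction proves the claim.

By the claim, if one type in a tree $T_P$ is active, then so are all its unlabelled types, and so is one of its label types if it has any. We then call $P$ active. For each pair $\Phi_\pm:Q\to P$, the claim gives the following.
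\begin{itemize}
\item If $P$ is active, so is $Q$, since $\Phi_+^T$ and $\Phi_-^T$ have no common null vector.
\item If label $k$ of $P^o$ or $P^e$ is active, so is label $k+1$ modulo $8$. If label $4$ is active, so is $Q$, since $\Phi_-^T\Psi_1^T\Psi_2^TR_4$ is injective.
\item If $P''$ is active, so is one of $P^o,P^e,P$, since $\Psi_1^T\Psi_2^T$ and the $R_k^T$ have no common null vector.
\item If $P'$ is active, so is $P''$, since $\Psi_2$ is injective.
\end{itemize}
So if any node is active, then $C$ is active, and then so is some type on the ring. It follows that in every case all types on the ring are active.

Let $\mathcal I$ be the set of these types. Each has $d_j=1$, so $\Xi_{\mathcal I}$ is a constant multiple of the whole minor on $\mathcal I$. That minor is the determinant of a weighted cycle and depends on $c_0$. This is a contradiction.
\end{proof}

\noindent\emph{Proof of Lemma \ref{irr}.} At $x=0$ and $c_j=0$ we have $(p_j,q_j)=(0,\pm1)$, because both wires of a lollipop have odd length. By (\ref{det}), $F(0,\dots,0)$ is then, up to sign, the determinant of $\hat A_0$ with the relays deleted. The components of the corresponding graph are paths of even order and spiders with exactly one arm of odd order. Such a forest has a perfect matching, so its adjacency matrix has an integer inverse. Hence $F(0,\dots,0)=\pm1$.

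If $j$ is a type on the ring, then $p_j$ divides $F_1$, and both have degree $1$ in $c_j$. So $F_1$ has an irreducible factor of multiplicity one, which is monic in $x$. Together with Lemma \ref{coprime}, this shows the following. Outside the zero set of a nonzero polynomial in $c_1,\dots,c_g$, the specializations of $F_0$ and $F_1$ are coprime, and $F_1$ has a simple root.

Choose $t_1,\dots,t_g$ successively, of large $2$-power orders, so as to avoid that zero set. We also require that $F(0,c)$ remains a nonzero polynomial in the unspecialized variables modulo every prime above $3$. Reduction modulo these primes preserves the orders of the $t_j$, so each step excludes only finitely many orders.

We check the hypothesis of Lemma \ref{dz} for $G=tF_0-(t^2+1)F_1$. Let $u+u^{-1}=F_0/F_1$. Since $\hat A$ is Hermitian, $F_0/F_1$ takes values in $[-2,2]$ on some real interval. If $u$ were in $\mathbb C(x)$, then $|u|=1$ on that interval, and hence on the whole real line. This is false near infinity. So $\mathbb C(x,u)$ has degree $2$ over $\mathbb C(x)$.

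Above a simple root of $F_1$ there is a place at which $u$ has a simple zero. So $t^e-u$ is irreducible by Eisenstein's criterion. Hence $G(t^e,x)$ is irreducible over $\mathbb C(x)$. As $F_0$ and $F_1$ are coprime, it is irreducible in $\mathbb C[t,x]$.

By Lemma \ref{dz}, we may choose $t_0$ of large $2$-power order so that $F$ is irreducible over $\mathbb Q^{\rm ab}$ and $F(0,c)$ is a unit at all primes above $3$. Every $c_j$ lies in the prime above $2$, so $F(0,c)\equiv\pm1$ at that prime. Let $f$ be the minimal polynomial over $\mathbb Q$ of a root of $F$. Then $F$ divides $f$, and the product of the conjugates of $F$ is a power of $f$. Therefore $f(0)$ is prime to $6$. \qed

\end{document}
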